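\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Isotropic media among anisotropic media]{Recovery of isotropic elastic media among all anisotropic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35R30, 35B60, 35L51, 74B05}

\begin{abstract}
We prove that every smooth isotropic elastic body in three dimensions is determined, among all smooth anisotropic bodies, by wave measurements made for a finite time on an arbitrarily small part of its boundary. The density and all 21 moduli of the second body are unknown. There is no convexity, non-trapping, analyticity, genericity or smallness assumption. Thus anisotropy can never be mistaken for heterogeneity in wave data, although it can be in travel time data. The proof does not require the anisotropic system to have the unique continuation property.
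\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove that local measurements of elastic waves decide whether a smooth body is isotropic, and determine it if it is, whatever the geometry of its rays.

The question comes from seismic tomography, where one has to tell anisotropy apart from heterogeneity. De Hoop, Uhlmann and Vasy \cite{dHUV}, and then Zou \cite{Zou}, recovered some of the parameters of a transversely isotropic medium from qP, qSV and qSH travel times. In these works the symmetry class is known in advance, and the rays satisfy geometric conditions such as the existence of a convex foliation. We are interested in removing both assumptions.

To state the results, let $\Omega\subset\RR^3$ be a bounded connected open set with smooth boundary. A \emph{medium} is a pair $(\rho,c)$, smooth on $\overline\Omega$, where $\rho>0$ and $c_{ijkl}=c_{jikl}=c_{klij}$ is a positive definite form on symmetric matrices. We write
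$$
Lu=-\dv(c\nabla u),\qquad A=\rho^{-1}L .
$$
The medium is \emph{isotropic} if $c(\varepsilon,\varepsilon)=\lambda(\tr\varepsilon)^2+2\mu\tr\varepsilon^2$. Its wave speeds are then $c_S=\sqrt{\mu/\rho}$ and $c_P=\sqrt{(\lambda+2\mu)/\rho}>c_S$, and $d_S$ denotes the distance in $\overline\Omega$ for the metric $c_S^{-2}dx^2$.

Let $\Gamma\subset\pa\Omega$ be open and non-empty. For $g\in C_c^\infty((0,T)\times\Gamma)$, let $u$ solve $(\pa_t^2+A)u=0$ with zero initial data and boundary value $g$. The local Dirichlet-to-Neumann map $\Lambda_{\Gamma,T}$ takes $g$ to the traction of $u$ on $(0,T)\times\Gamma$. Objects belonging to a second medium carry a tilde. Our main result is:

\begin{thm}\label{thm:bdy}
Let $(\rho,c)$ be an isotropic medium and $(\tilde\rho,\tilde c)$ an arbitrary medium on $\Omega$. If $\Lambda_{\Gamma,T}=\tilde\Lambda_{\Gamma,T}$ for some $T>2\sup_{x\in\Omega}d_S(x,\Gamma)$, then $\tilde\rho=\rho$ and $\tilde c=c$.
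\end{thm}

We deduce this from a statement with interior sources. For a source $h$, let $u^h$ solve $(\pa_t^2+A)u^h=h$ with zero initial and Dirichlet data.

\begin{thm}\label{thm:int}
Let $(\rho,c)$ be isotropic and $(\tilde\rho,\tilde c)$ arbitrary, and suppose that they agree on a non-empty open set $O\subset\Omega$. Let $T>2\sup_{x\in\Omega}d_S(x,O)$. If $u^h=\tilde u^h$ on $(0,T)\times O$ for all $h\in C_c^\infty((0,T)\times O)$, then the media agree on $\Omega$.
\end{thm}

Travel times cannot give such a result, even with a convex foliation. Take constant $c_S,c_P$ in a ball, and a radial diffeomorphism $r\mapsto R(r)$ which is close to the identity and equal to it near the center and the boundary. In the notation of \cite{dHUV}, define a transversely isotropic medium with radial axis by
$$
a_{55}=a_{66}=c_S^2,\qquad a_{11}=c_P^2r^2/R^2,\qquad a_{33}=c_P^2/(R')^2,\qquad E=0 .
$$
Both shear waves have speed $c_S$, and the qP metric is the pull-back of $c_P^{-2}dx^2$. So all three lens relations are those of the homogeneous isotropic ball, while $a_{11}\not\equiv a_{33}$ unless $R$ is the identity. This is the familiar diffeomorphism freedom, cf.\ \cite{MR}.

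We now describe earlier work. When \emph{both} media are isotropic, uniqueness of the wave speeds under geometric assumptions is due to Rachele \cite{Ra} and to Stefanov, Uhlmann and Vasy \cite{SUV}; see also \cite{ISY}. The static isotropic problem was recently solved in \cite{OAI}, and the fixed frequency and finite time isotropic problems are treated in \cite{DDDZ}. For anisotropic media, uniqueness is known in piecewise analytic classes \cite{CNO,dHNZ}, and generically at the boundary \cite{ISSW}. The result closest to ours is that of Lassas, Ma, Oksanen, Salo and Zhai \cite{LMOSZ}, who determine a fully anisotropic perturbation in the scattering problem \emph{linearized} at a \emph{homogeneous} isotropic medium. Theorem~\ref{thm:bdy} is a nonlinear and global statement at every smooth isotropic medium. We do not settle the case of two arbitrary anisotropic media.

The main difficulty is that unique continuation is not available for the second medium. Its characteristics have variable multiplicity, and even smooth elliptic equations may then lack this property \cite{Pl}. Consequently the boundary control method \cite{Be} gives only an isometry $U$ intertwining $A$ with $\tilde A$, and does not show that $U$ is local or onto.

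We use instead a weaker property which \emph{every} medium has: a wave front cannot travel at a speed strictly between the two largest wave speeds. This suffices to show that, near a point where the media begin to differ, $U$ moves supports essentially in one direction only. Hence $U$ preserves the exponential decay of solutions, and we can test the difference of the media against products of exponential solutions, in the spirit of Calder\'on. The interactions of P and S waves then detect all 22 components of this difference.

\section{Unique continuation}

We first recall the result of Eller, Isakov, Nakamura and Tataru, which rests on \cite{Ta}. For its global form see also \cite{BL}.

\begin{thm}[\cite{EINT}]\label{thm:eint}
Let the medium be isotropic. Suppose that a smooth solution of $(\pa_t^2+A)u=0$ vanishes, near some point, on one side of a smooth hypersurface whose conormal $\theta\,dt+\xi\cdot dx$ there satisfies $|\theta|<c_S|\xi|$. Then $u$ vanishes near that point. Consequently, a solution in $(-T,T)\times\Omega$ which vanishes on $(-T,T)\times O$, with $O$ open, vanishes where $|t|+d_S(x,O)<T$.
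\end{thm}

The last statement applies to weak solutions after mollification in $t$.

For an arbitrary medium, let $G(x,\xi)$ be the principal symbol of $A$, and let $G_1\le G_2\le G_3$ be its eigenvalues for real $\xi$.

\begin{prop}\label{prop:gap}
For an arbitrary medium, the local conclusion of Theorem~\ref{thm:eint} holds if the conormal satisfies $G_2(x,\xi)<\theta^2$ and $G_3(x,\xi)\ne\theta^2$.
\end{prop}

\begin{proof}
Translating, and reversing time if needed, we may assume that the point is the origin and that locally $\supp u\subset\{t\ge\vartheta(x)+|x|^2\}$. Here $\vartheta(0)=0$, and $p=\nabla\vartheta(x)$ satisfies $G_2(x,p)<1$ and $G_3(x,p)\ne1$ for small $x$. Put $v(s,x)=\chi(s)u(s+\vartheta(x),x)$, where $\chi=1$ for $s\le\delta$ and $\chi=0$ for $s\ge2\delta$. For small $\delta$, $v$ has compact support in $s\ge0$, and it solves the transformed equation for $s<\delta$.

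Let $V(\tau)=\int e^{-\tau s}v\,ds$. We take $\tau=Nz$, with $N$ large and $z\in D=\{|z-1|\le1/2\}$. Then $QV=O(e^{-\delta N/2})$ in $L^2$, where $Q$ is a semiclassical differential operator with parameter $1/N$ and principal symbol
$$
q(x,\xi,z)=z^2+G(x,\xi+izp)=z^2\big(I-G(x,p+\xi/(iz))\big).
$$

For real $\xi\ne0$, consider the real sextic $\varsigma\mapsto\det(I-G(x,p+\varsigma\xi))$. On each real half-line both $G_1$ and $G_2$ pass through the value $1$. So the sextic has at least four real roots counted with multiplicity, and at most one conjugate pair of non-real roots. Thus $\det q$ has at most one zero in $\re z>0$, counted with multiplicity. This is also true for $\xi=0$. The leading coefficient of $\det q$ in $z$ is $\det(I-G(x,p))\ne0$, and $q$ is elliptic for large $\xi$. Hence, for some $z_*=z_*(x,\xi)$,
$$
\|q^{-1}\|\le C\langle\xi\rangle^{-2}\max(1,|z-z_*|^{-1}),\qquad z\in D .
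$$

Let $m(z)=e^{-\beta N|z-1|^2}$, $\varrho=(\beta N)^{-1/2}<1/12$ and $D'=\{|z-1|\le1/4\}$. On the disk $|z-z_*|\le2\varrho$, the weight $m$ is uniformly comparable to the squared modulus of a holomorphic exponential. Circular means of subharmonic functions increase with the radius. So for holomorphic $F$, the integral of $|F|^2m$ over $|z-z_*|\le\varrho$ is bounded by a constant times its integral over $\varrho\le|z-z_*|\le2\varrho$. It follows that
$$
\langle\xi\rangle^4\int_{D'}|F|^2m\le C\beta N\int_D|qF|^2m .
$$

Take a partition $\sum\chi_j^2=1$ in $x$ at the scale $N^{-1/2}$. Apply this inequality to the semiclassical Fourier transform of $\chi_jV$, with $x$ frozen at a point of $\supp\chi_j$. Freezing the coefficients, commuting with $\chi_j$ and restoring lower order terms all produce errors of relative size $O(N^{-1/2})$. With $\|\cdot\|_2$ the semiclassical $H^2$ norm, we obtain
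$$
\int_{D'}\|V\|_2^2\,m\le C\beta N\int_D\|QV\|^2m+C\beta\int_D\|V\|_2^2\,m ,
$$
where $C$ is independent of $\beta$ and $N$. Fix $\beta$ with $C\beta\le1/2$. The part of the last integral over $D'$ is absorbed, and the rest is $O(e^{-\beta N/16})$.

The mean value inequality now gives $\|V(N)\|=O(e^{-aN})$ for some $a>0$. Since $V$ is entire of exponential type and bounded for $\re\tau\ge0$, the Phragm\'en--Lindel\"of theorem in the two quadrants shows that $e^{a\tau}V$ is bounded for $\re\tau\geq0$. By the Paley--Wiener theorem, $v=0$ for $s<a$.
\end{proof}

\section{Proof of Theorem~\ref{thm:int}}

Throughout this section $f=(\tilde\rho-\rho,\tilde c-c)$, a function with values in $\RR^{22}$. Let $\Omega_0$ be the union of the components of $\Omega\setminus\supp f$ that meet $O$, and let $F=\Omega\setminus\Omega_0$. We have to show that $F$ is empty.

\subsection{The intertwining operator}

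We regard $A$ and $\tilde A$ as self-adjoint operators on $L^2(\rho\,dx)$ and $L^2(\tilde\rho\,dx)$, with Dirichlet conditions. The first step is the usual one in the boundary control method.

\begin{lemma}\label{lemma:U}
There is an isometry $U:L^2(\rho\,dx)\to L^2(\tilde\rho\,dx)$ with $UA\subset\tilde AU$. It is bounded on $H_0^1$. Moreover $Ug=g$ on $\Omega_0$ for every $g$, and $Ug=g$ everywhere if $g$ is supported in $\Omega_0$.
\end{lemma}

\begin{proof}
The function $w(t,s)=\langle u^h(t),u^{h'}(s)\rangle$ vanishes for small $t$ and for small $s$, and satisfies Blagoveshchenskii's identity
$$
(\pa_t^2-\pa_s^2)w=\langle h(t),u^{h'}(s)\rangle-\langle u^h(t),h'(s)\rangle .
$$
So it is the same for both media when $t+s<T$. Thus $u^h(t)\mapsto\tilde u^h(t)$, $t<T/2$, defines an isometry $U$ on the span of these states.

Choose $\sup d_S(\cdot,O)<T_1<T_0<T/2$. The states $u^h(T_0)$ with $h$ supported in $t<T_1$ need not be considered separately from those with $h$ supported in $t<T_0$; we use the latter, which are dense. Indeed, if $g$ is orthogonal to all of them, then $A^{-1/2}\sin(t\sqrt A)g$ vanishes on $(-T_0,T_0)\times O$, and $g=0$ by Theorem~\ref{thm:eint}. Thus $U$ extends to all of $L^2$, and $Ug=g$ on $O$.

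For such a source $h$, we have $Au^h(T_0)=-u^{\pa_t^2h}(T_0)$, and likewise for $\tilde A$. To pass to the full domain, fix $0<t<\min(T_0-T_1,T/2-T_0)$ and use Duhamel's formula:
$$
2\cos(t\sqrt A)u^h(T_0)=u^h(T_0+t)+u^h(T_0-t)-\int_0^t\frac{\sin((t-s)\sqrt A)}{\sqrt A}h(T_0-s)\,ds .
$$
The last term is the state at time $t$ generated by the source $h(T_0-\cdot)$. So each term on the right is mapped by $U$ to its counterpart. By density, $U\cos(t\sqrt A)=\cos(t\sqrt{\tilde A})U$ for small $t$. Hence $U$ maps each eigenfunction $\phi$ of $A$ to an eigenfunction of $\tilde A$ with the same eigenvalue. This gives $UA\subset\tilde AU$ and, by Korn's inequality, the bound on $H_0^1$.

In $\Omega_0$ the function $U\phi-\phi$ solves the isotropic eigenvalue equation, and it vanishes on $O$. By Theorem~\ref{thm:eint}, applied to the associated time-harmonic wave, it vanishes on $\Omega_0$. So $Ug=g$ on $\Omega_0$ for all $g$. The last claim follows since $U$ is an isometry.
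\end{proof}

Let $S\subset\Omega\times\Omega$ be the support of the Schwartz kernel of $U$. In a pair $(x,y)\in S$, the point $x$ is the input variable and $y$ the output variable. By Lemma~\ref{lemma:U}, $S$ is contained in the union of the diagonal and $F\times F$.

As in \cite[Section~8.5]{Ho}, we study $S$ through its normals. By a \emph{normal} of a closed set at one of its points we mean the differential there of a $C^1$ function whose restriction to the set has a local maximum at that point.

\begin{lemma}\label{lemma:normal}
If $(\xi,\eta)$ is a normal of $S$ at $(x,y)$, then there is $\theta\in\RR$ such that
\begin{equation}\label{eq:normal}
|\theta|\in\{c_S(x)|\xi|,\,c_P(x)|\xi|\},\qquad
\theta^2\in[0,\tilde G_2(y,\eta)]\cup\{\tilde G_3(y,\eta)\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E(t,x,y)$ be the kernel of $U\cos(t\sqrt A)=\cos(t\sqrt{\tilde A})U$ with respect to $\rho\,dx$. It solves the first wave equation in $(t,x)$ and the second in $(t,y)$. By finite speed of propagation, $\supp\mathcal E\cap\{t=0\}=\{0\}\times S$.

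We first show that every normal $d\Phi=(\theta,\xi,\eta)$ of $\supp\mathcal E$, at a point $(\bar t,\bar x,\bar y)$, satisfies \eqref{eq:normal}. We may assume that the maximum of $\Phi$ is strict. Pair $\mathcal E$ with a test function of $y$ supported within $1/j$ of $\bar y$, and mollify in $t$ at a scale at most $1/j$. This gives a smooth solution $u_j$ of the first equation, and we can arrange that $\supp u_j$ comes within $1/j$ of $(\bar t,\bar x)$.

Take smooth $\Phi_j\to\Phi(\cdot,\cdot,\bar y)$ in $C^1$, and maximize $\Phi_j$ over the part of $\supp u_j$ in a small closed ball. By strictness, the maximum points tend to $(\bar t,\bar x)$. At these points $d\Phi_j$ satisfies the first condition in \eqref{eq:normal}, by Theorem~\ref{thm:eint} and Proposition~\ref{prop:gap}. The condition is closed, so it holds in the limit. Exchanging $x$ and $y$, and using only Proposition~\ref{prop:gap}, we get the second condition.

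Now let $\phi|_S$ have a strict local maximum at $(x,y)$. Then $\phi-jt^2$ has local maxima on $\supp\mathcal E$ at points tending to $(0,x,y)$. The corresponding $\theta_j$ are bounded by the first condition, and we pass to the limit along a subsequence.
\end{proof}

\subsection{The support of the intertwining operator}

Suppose from now on that $F\ne\emptyset$. There is then a closed ball in $\Omega$ whose interior lies in $\Omega_0$ and whose boundary meets $F$. We take a point of contact as the origin, with outer normal $\nu=(0,0,1)$. Let $d$ be the signed distance to the sphere of half the radius that is internally tangent at $0$, positive outside that sphere. Then
\begin{equation}\label{eq:lens}
0\in\supp f,\qquad f(0)=0,\qquad \nabla d(0)=\nu,\qquad d(x)\ge c_0|x|^2\ \text{ on }F,
\end{equation}
with $c_0>0$. For small $s$ let $\epsilon(s)=\sup_{d\le s}|f|$. This function is continuous and vanishes for $s\le0$.

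\begin{prop}\label{prop:cone}
There is $C_1>0$ such that, with $r(s)=C_1\int_0^s\epsilon$,
\begin{equation}\label{eq:cone}
\nu\cdot(y-x)+\tfrac13|y-x|\le r(d(y))
\end{equation}
for all $(x,y)\in S$ with $x$ sufficiently close to $0$.
\end{prop}

\begin{proof}
Write $w=y-x$. We need only consider $x\in F$.

\emph{Step 1: $|w|\le Cd(x)$.} Let $x'\in\Omega_0$, and let $C_0$ exceed all wave speeds of the second medium. For $g$ supported near $x'$ we have $U\cos(t\sqrt A)g=\cos(t\sqrt{\tilde A})g$. So, if $g'$ is supported sufficiently near $y$, the wave $\cos(t\sqrt A)U^*g'$ vanishes near $x'$ for $|t|<|x'-y|/C_0$. By Theorem~\ref{thm:eint}, $(x,y)\in S$ implies $|x'-y|\le C_0d_S(x,x')$. Now let $x'$ tend to the point of $\{d\le0\}$ nearest to $x$.

\emph{Step 2: $\nu\cdot w+|w|=o(d(x))$ as $x\to0$.} Let $K$ consist of $0$ and of all limits of $w_j/d(x_j)$, where $(x_j,y_j)\in S$, $x_j\in F\setminus\{0\}$ and $x_j\to0$. By Step 1, $K$ is compact. So $\sigma(e)=\max_{k\in K}e\cdot k$ is continuous and non-negative. Put $\kappa=c_P(0)/c_S(0)>1$. We claim that
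\begin{equation}\label{eq:dichotomy}
|e+\sigma(e)\nu|\in[0,1]\cup\{\kappa\}\qquad\text{for }|e|=1 .
\end{equation}

This is clear if $\sigma(e)=0$. Otherwise take a sequence realizing $\sigma(e)$, and put $d_j=d(x_j)$ and $\phi=e\cdot w-\sigma(e)d(x)$. There are positive $\delta_j\to0$ such that $\phi(x_j,y_j)\ge-\delta_jd_j$, while $\phi\le\delta_jd_j$ on the compact set $S\cap\{|x-x_j|\le d_j/2\}$. The maximum of $\phi-9\delta_j|x-x_j|^2/d_j$ on this set is therefore attained where $|x-x_j|<d_j/2$. We obtain normals of $S$ converging to $(-e-\sigma(e)\nu,e)$, at points converging to $(0,0)$. The media agree at $0$, so there \eqref{eq:normal} implies $|\xi|\le|\eta|$ or $|\xi|=\kappa|\eta|$. This proves \eqref{eq:dichotomy}.

Since $y_j\in F$, we have $d(y_j)\ge0$, and so $\sigma(-\nu)\le1$. Thus the first alternative in \eqref{eq:dichotomy} holds at $e=-\nu$. By connectedness of the sphere it holds for all $e$. Hence $\sigma(e)=0$ whenever $e\cdot\nu\ge0$. So $K$ lies in the half-line generated by $-\nu$, as required.

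\emph{Step 3.} The eigenvalues $\tilde G_j(y,\eta)$ differ from $G_j(x,\eta)$ by at most $C(|w|+|f(x)|)|\eta|^2$. By \eqref{eq:normal}, the normals of $S$ near $(0,0)$ therefore satisfy
\begin{equation}\label{eq:onesided}
|\xi|\le\tfrac{1+\kappa}2|\eta|\quad\Longrightarrow\quad
|\xi|\le\big(1+C|w|+C|f(x)|\big)|\eta| .
\end{equation}
Fix $C_1>20C$, then a small $\delta>0$. By Step 2 we can choose a small $s_0\le1/(4C_1)$ such that $\nu\cdot w+|w|\le\delta d(x)$ on the compact set $S\cap\{x\in F,\ d(x)\le s_0\}$. On this set consider, with $d=d(x)$,
$$
\phi=\nu\cdot w+(\tfrac34-C_1d)|w|-r(d)-4\delta s_0^{-1}(d-s_0/2)_+^2 .
$$

Suppose that its maximum is positive. At the maximum point $w\ne0$ and $d<s_0$, so this is a local maximum on $S$. The corresponding normal is
$$
\eta=\nu+(\tfrac34-C_1d)\frac w{|w|},\qquad \xi=-\eta-m\nabla d,
$$
where $0\le m-C_1(|w|+\epsilon(d))\le4\delta$. We have $1/4\le|\eta|\le2$, and $\eta\cdot\nabla d\ge1/5$ if $s_0$ is small. Thus
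$$
(1+m/20)|\eta|\le|\xi|\le(1+4m)|\eta| .
$$
For small $\delta$ and $s_0$ this contradicts \eqref{eq:onesided}.

So $\phi\le0$, and $\nu\cdot w+|w|/2\le r(d(x))$ when $d(x)\le s_0/2$. Since $r'(0)=0$, we have $r(d(x))\le r(d(y))+|w|/6$ near $0$. This proves \eqref{eq:cone}.
\end{proof}

From now on we write $r$ for $r\circ d$.

\subsection{Pairs of plane waves}

In this subsection the isotropic medium is frozen at a point. The dot product is complex bilinear, $p^2=p\cdot p$, and $ab$ denotes the symmetric matrix $(a\otimes b+b\otimes a)/2$.

For $p\in\Cx^3$ with $p^2\ne0$, put $V_P(p)=\Cx p$ and $V_S(p)=p^\perp$. If $j\in\{P,S\}$ and $a\in V_j(p)$, then $ae^{p\cdot x}$ solves $Au=zu$ with $z=-c_j^2p^2$. For $\zeta\in\Cx^3\setminus0$ and $j,l\in\{P,S\}$, let
$$
W_{jl}(\zeta)=\{p:\ c_j^2p^2=c_l^2p'^2\ne0\},\qquad p'=\zeta-p .
$$
This is a non-empty Zariski open subset of a plane if $j=l$, and of an irreducible quadric otherwise. On it, the gradient $2(c_j^2p+c_l^2p')$ of the defining equation does not vanish. So $W_{jl}(\zeta)$ is a connected complex surface, and its points can be continued smoothly as $\zeta$ and the speeds vary.

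To $p\in W_{jl}(\zeta)$, $a\in V_j(p)$ and $a'\in V_l(p')$ we associate the linear functional
\begin{equation}\label{eq:beta}
\beta(\varrho,C)=C(ap,a'p')-z\varrho\,a\cdot a'
\end{equation}
on the space $\Cx^{22}$ of perturbations $(\varrho,C)$ of density and stiffness. It is unchanged when the two waves are exchanged.

\begin{lemma}\label{lemma:span}
For every $\zeta\ne0$, the functionals \eqref{eq:beta} span the dual of $\Cx^{22}$.
\end{lemma}

\begin{proof}
The property is open in $\zeta$, and is invariant under scaling and $SO(3,\Cx)$. The non-null vectors form a single dense orbit. So it suffices to treat $\zeta^2=0$. Choose a basis $\zeta,e,\eta$ with $\zeta\cdot\eta=e\cdot e=1$ and all other products zero. Suppose that $(\varrho,C)$ is annihilated by all the functionals. By homogeneity we may use any pair with $p+p'$ a non-zero multiple of $\zeta$.

Take $p=e+s\zeta$ and $p'=-e$. Two S waves, with $a'=\eta$ and with $a=\zeta$ or $a=\eta-se$, give
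$$
C(\zeta e+s\,\zeta\zeta,\eta e)=c_S^2\varrho,\qquad
C\big(\eta e+s(\eta\zeta-ee)-s^2\zeta e,\ \eta e\big)=0 .
$$
Comparing powers of $s$, and then using two P waves with the same $p,p'$, we get
\begin{equation}\label{eq:alg1}
\varrho=0,\qquad C(\zeta e,\eta e)=C(\eta e,\eta e)=C(ee,ee)=0 .
\end{equation}
Next let $\kappa=c_P/c_S$. Take the P wave with $p=\eta-s\zeta$, and the S wave with $p'=-\eta+\kappa^2s\zeta$ and $a'=\eta+\kappa^2s\zeta$. The terms of order $0$ and $1$ in $s$ give
\begin{equation}\label{eq:alg2}
C(\eta\eta,\eta\eta)=C(\eta\zeta,\eta\eta)=0 .
\end{equation}

The common kernel of the functionals is invariant under the Borel subgroup preserving $\Cx\zeta$. If it is not zero, it contains a highest weight vector. Stiffness tensors decompose into irreducible representations of dimensions $9,5,5,1,1$. As quadratic forms in $\varepsilon$, the highest weight vectors are
$$
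b_1(\zeta\cdot\varepsilon\zeta)^2,\qquad
b_2(\tr\varepsilon)(\zeta\cdot\varepsilon\zeta)+b_3(\varepsilon\zeta)^2,\qquad
b_4(\tr\varepsilon)^2+b_5\tr\varepsilon^2 .
$$
In the first case $C(\eta\eta,\eta\eta)=b_1$. In the second, $C(\eta e,\eta e)=b_3/4$, and $C(\eta\zeta,\eta\eta)=b_2/2$ once $b_3=0$. In the third, $C(\zeta e,\eta e)=b_5/2$ and $C(ee,ee)=b_4+b_5$. So \eqref{eq:alg1} and \eqref{eq:alg2} exclude all three.
\end{proof}

By analytic continuation, the lemma remains true if in each $W_{jl}(\zeta)$ we use only a non-empty open set, or an open piece of a totally real surface.

We apply this with the speeds frozen at a point $\bar x$ near $0$, and with
$$
\zeta=ik-\tau\omega,\qquad k\in\RR^3,\quad\tau\ge0,\quad\gamma=(|k|^2+\tau^2)^{1/2}>0,
$$
where $\omega\in\RR^3$ is near $\nu$. A \emph{family} consists of fixed $j,l$ and a choice of $p,p',z,a,a'$ as above, smooth in $(k,\tau,\bar x,\omega)$ and homogeneous in $(k,\tau)$ of degrees $1,1,2,0,0$. We require that $p_3p_3'\ne0$, and that $p$ be purely imaginary when $\tau=0$. Then $\alpha=\re p/\tau$ and $\im z/\tau$ are smooth up to $\tau=0$.

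\begin{lemma}\label{lemma:families}
The set $\{(k,\tau)\ne0:\tau\ge0\}$ is covered by the relative interiors of finitely many closed cones, each carrying $22$ families whose functionals \eqref{eq:beta} form a basis. At $\bar x=0$, $\omega=\nu$, each family satisfies:
\begin{enumerate}
\item $|(\alpha_1,\alpha_2)|<-\alpha_3/4$.
\item Let $\vartheta\in\{2/3,1\}$, $c_*\in\{c_S,c_P\}$ and $g=-\alpha-\vartheta\nu$. If $\xi\in\RR^3$ solves
$$
|\xi|^2-\tau^2|g|^2=\frac{\re z}{c_*^2},\qquad 2\xi\cdot g=\frac{\im z}{\tau c_*^2},
$$
then $\xi_3+i\tau g_3\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditions are open. By compactness it suffices to work at one point $(k,\tau)$ with $\gamma=1$.

Suppose first that $\tau>0$. The equation of $W_{jl}$ is non-constant in $p_3$, so it has a solution with $p_1,p_2$ imaginary. Then $\re p$ and $\re p'$ are multiples of $\nu$ with sum $-\tau\nu$. After exchanging the waves if necessary, (1) holds on a non-empty open subset of $W_{jl}$. On $W_{jl}$ the function $p_3$ is either non-constant or equal to $\zeta_3/2$. So on a smaller open set we also have $\alpha_3\notin\{-2/3,-1\}$, which gives (2) and $p_3'\ne0$. Lemma~\ref{lemma:span} provides a basis from these points, and the implicit function theorem extends them to families.

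Suppose now that $\tau=0$. We use the points $p=iq$, $p'=iq'$ with $q,q'$ real and $q_3q_3'\ne0$. They form a dense open subset of a real plane or sphere, so again they provide a basis. Put $V=c_j^2q+c_l^2q'\ne0$. Any real $\alpha$ with
$$
V\cdot\alpha=-c_l^2q_3'
$$
is realized by a family through the given point. Indeed, set $p=i\gamma q+\tau\alpha+tV$ and solve the equation of $W_{jl}$ for $t$. By uniqueness $t$ is imaginary when $\tau=0$, and the condition on $\alpha$ says that $\pa_\tau t=0$ at the given point.

If $V_3\ne0$, take $\alpha=-c_l^2q_3'\nu/V_3$. Exchanging the waves replaces $\alpha$ by $-\nu-\alpha$, so we may assume $\alpha_3<0$. If $V_3=0$, then $\alpha_3$ is free, and we take it large and negative. In both cases (1) holds, and
$$
|q\cdot\alpha|>(c_P/c_S)\,|q|\,|(\alpha_1,\alpha_2)| .
$$
The equations in (2) now read $|\xi|=c_j|q|/c_*$ and $\xi\cdot g=-c_j^2q\cdot\alpha/c_*^2$. The last inequality shows that they have no solution with $\xi_3=0$.
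\end{proof}

\subsection{Approximate solutions and Carleman estimates}

Let
$$
\varphi=d-C_4d^2,\qquad\omega=\nabla\varphi(\bar x),\qquad X=x-\bar x .
$$
We choose large constants $C_2,C_3,C_4$ in this order, and then a small ball $B$ centered at $0$. All estimates are uniform over the finitely many families, for $\bar x$ sufficiently close to $0$ and $\tau$ large.

For each family we use the geometric optics ansatz
$$
u^0=e^{\phi}\sum_{m=0}^Na_m,\qquad v^0=e^{\phi'}\sum_{m=0}^Na_m'
$$
for the equation $(L-z\rho)u=0$. The phases are homogeneous of degree $1$ in $(k,\tau)$, and $a_m,a_m'$ of degree $-m$. The eikonal equations and initial conditions are
\begin{align*}
&c_j(x)^2(\nabla\phi)^2+z=0,&&\phi|_{X_3=0}=p\cdot X,&&\nabla\phi(\bar x)=p,\\
&c_l(x)^2(\nabla\phi')^2+z=0,&&\phi'|_{X_3=0}=p'\cdot X-C_3\tau|X|^2,&&\nabla\phi'(\bar x)=p' .
\end{align*}
Since $z\ne0$, the splitting $\Cx^3=V_P(\nabla\phi)\oplus V_S(\nabla\phi)$ is smooth. As usual, the component of $a_m$ in $V_j(\nabla\phi)$ solves a transport equation along $\nabla\phi$, and the other component is determined by the preceding terms. The same holds for $a_m'$. We give data on $X_3=0$ such that $a_0(\bar x)=a$ and $a_0'(\bar x)=a'$.

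As the phases are complex, we solve these equations only formally. Since $p_3p_3'\ne0$, they have unique solutions as Taylor series at $X=0$, depending smoothly on the parameters. At $\tau=0$ the eikonal equations are real after division by $i$. So the equations also have unique solutions as Taylor series in $\tau$, with coefficients smooth in $X$, obtained by integration along real rays. The two expansions are compatible, by uniqueness. Borel's lemma then gives smooth homogeneous phases and amplitudes that satisfy all the equations to infinite order on $\{X=0\}\cup\{\tau=0\}$. Hence
$$
|(L-z\rho)u^0|\le C\gamma^2\big(\gamma^{-N}+(\tau|X|^2/\gamma)^N\big)e^{\re\phi},
$$
and similarly for $v^0$.

The functions $\re\phi/\tau$ and $\re\phi'/\tau$ are smooth up to $\tau=0$. Put
$$
\Psi=\alpha\cdot X+C_2|X|^2 .
$$
We can arrange that on $B$
\begin{equation}\label{eq:phases}
\re\phi\le\tau(\Psi-|X|^2),\qquad
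\re\phi'\le-\tau\big(\Psi+\varphi-\varphi(\bar x)+|X|^2\big).
\end{equation}
The first inequality holds for large $C_2$. In the second, the two sides agree to first order at $\bar x$. The Hessian of their difference is made negative definite on $X_3=0$ by the choice of $C_3$, and then on $\RR^3$ by the choice of $C_4$. From \eqref{eq:phases} we get
\begin{equation}\label{eq:residual}
|(L-z\rho)u^0|\le C\gamma^{2-N}e^{\tau\Psi},\qquad
|(L-z\rho)v^0|\le C\gamma^{2-N}e^{-\tau(\Psi+\varphi-\varphi(\bar x))}.
\end{equation}

Below, $n$ denotes an exponent which may change from line to line but is \emph{independent of $N$}.

\begin{lemma}\label{lemma:carleman}
Let $\Theta=\Psi$, or $\Theta=-\Psi-\vartheta\varphi$ with $\vartheta\in\{2/3,1\}$. Then
\begin{equation}\label{eq:carleman}
\|e^{\tau\Theta}v\|_{H^1}\le C\gamma^n\|e^{\tau\Theta}(L-z\rho)v\|_{H^{-1}},\qquad v\in C_c^\infty(B).
\end{equation}
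\end{lemma}

\begin{proof}
We follow the commutator argument of \cite[Chapter~28]{Ho}, keeping it uniform as $\tau/\gamma\to0$. Let $c_*$ be either speed. Write $e^{\tau\Theta}(-\Delta-z/c_*^2)e^{-\tau\Theta}=P_1+i\tau P_2$, with $P_1,P_2$ symmetric. Their symbols are
$$
\sigma_1=|\xi|^2-\tau^2|\nabla\Theta|^2-\frac{\re z}{c_*^2},\qquad
\sigma_2=2\xi\cdot\nabla\Theta-\frac{\im z}{\tau c_*^2}.
$$
On $\sigma_1=\sigma_2=0$ the vector $q=\xi+i\tau\nabla\Theta$ has length comparable to $\gamma$, and
$$
\{\sigma_1,\sigma_2\}=4\Theta''(q,\bar q)+O(\gamma^2),
$$
where the error does not involve $\Theta''$.

Consider $x=\bar x=0$. For $\Theta=\Psi$ the bracket exceeds $\gamma^2$ if $C_2$ is large. For the other weights, Lemma~\ref{lemma:families}(2) bounds $|q_3|/\gamma$ from below, so the same holds if $C_4$ is large. By continuity and homogeneity, near $\overline B$,
$$
\{\sigma_1,\sigma_2\}+C\Big(\frac{\sigma_1^2}{|\xi|^2+\gamma^2}+\sigma_2^2\Big)\ge C^{-1}(|\xi|^2+\gamma^2).
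$$
Now $\|(P_1+i\tau P_2)W\|^2=\|P_1W\|^2+\tau^2\|P_2W\|^2+\tau\langle i[P_1,P_2]W,W\rangle$. G\aa rding's inequality with large parameter $\gamma$ gives, for large $\tau$,
$$
\tau\big(\|\nabla W\|^2+\gamma^2\|W\|^2\big)\le C\|(P_1+i\tau P_2)W\|^2 .
$$

Let $g=(A-z)v$. As in \cite{EINT}, the triple $(v,\dv v,\curl v)$ solves a system with diagonal principal part, whose entries are $-c_S^2\Delta-z$ and $-c_P^2\Delta-z$. The remaining terms are of first order and independent of $z$, and the right hand side is $(g,\dv g,\curl g)$. The first order terms are absorbed for large $\tau$. This proves \eqref{eq:carleman}, on a slightly larger ball, with the $H^1$ norm on the right.

Finally, $P=e^{\tau\Theta}(L-z\rho)e^{-\tau\Theta}$ is elliptic with large parameter $\gamma$ in a region $|\xi|\ge C\gamma$. Let $J$ be a compactly microlocalized semiclassical cutoff, equal to $1$ near $\overline B\times\{|\xi|\le C\gamma\}$. For $W$ supported in $B$, the elliptic parametrix bounds the $H^1$ norms of $(1-J)W$ and $[P,J]W$ by $C\gamma^n\|PW\|_{H^{-1}}+O(\gamma^{-\infty})\|W\|$. Applying the estimate already proved to $JW$ gives \eqref{eq:carleman}.
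\end{proof}

The operator $L-z\rho$ is its own transpose. By the Hahn--Banach theorem, \eqref{eq:residual} and \eqref{eq:carleman} with $\Theta=\Psi$ give an exact solution $u$ of $(L-z\rho)u=0$ in $B$ such that
\begin{equation}\label{eq:exact}
\|e^{-\tau\Psi}(u-u^0)\|_{H^1(B)}\le C\gamma^{n-N}.
\end{equation}

The next lemma is where the support of $U$ is used. Fix an upper bound $b$ for $-\alpha_3$ over all families.

\begin{lemma}\label{lemma:weighted}
For $g$ compactly supported in $B$,
$$
\|e^{-\tau(\Psi+br)}Ug\|_{H^1(B)}\le C\tau^n\|e^{-\tau\Psi}g\|_{H^1}.
$$
The same holds with $L^2$ norms. On a subset of $B$ at a fixed positive distance from $\supp g$, it holds with an extra factor $e^{-\delta\tau}$ on the right, for some $\delta>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:families}(1), $|\nabla\Psi-\alpha_3\nu|\le|\alpha_3|/4$ on $B$. So \eqref{eq:cone} gives
$$
\Psi(x)\le\Psi(y)+br(y)-|\alpha_3||x-y|/12,\qquad(x,y)\in S\cap(B\times B).
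$$
Split $g$ into $O(\tau^3)$ pieces by a smooth partition of unity at the scale $1/\tau$. On each piece $\tau\Psi$ is constant up to $O(1)$. The inequality above then bounds the weight on the support of the image of that piece. Apply the unweighted bounds of Lemma~\ref{lemma:U} to each piece, and sum.
\end{proof}

\subsection{End of the proof}

Let $\varphi_1=\varphi-2br$. This is a function of $d$. We take $B$ so small that its derivative with respect to $d$ lies in $[1/2,1]$ where $d\ge0$. Put
$$
M_\tau=\max_{\overline B}|f|e^{-\tau\varphi_1},
$$
let $x_\tau$ be a maximum point, and let $m_\tau=|f(x_\tau)|\ge M_\tau$. By \eqref{eq:lens}, $M_\tau\ge e^{-o(\tau)}$ and $x_\tau\to0$.

We have $m_\tau=O(\tau^{-\infty})$. Indeed, $|f|\le m_\tau e^{-\sqrt\tau/4}$ at the points $x_\tau-j\tau^{-1/2}\nu$, $1\le j\le J$, while the $J$th finite difference of $f$ with this step is $O(\tau^{-J/2})$. Also $|f|\le m_\tau$ where $d\le d(x_\tau)$, so $r(x_\tau)=O(m_\tau)$. Therefore, for large $\tau$,
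\begin{equation}\label{eq:Mm}
e^{\tau\varphi(x_\tau)}M_\tau\le2m_\tau .
\end{equation}

Since $-\log m_\tau$ tends to infinity and is $o(\tau)$, there are infinitely many powers $\tau$ of $3$ with $m_{\tau/3}\le m_\tau^{1/4}$. We restrict $\tau$ to these. From the definitions, $M_{2\tau/3}^2\le M_{\tau/3}M_\tau$ and $M_{\tau/3}^3\le m_{\tau/3}^2M_\tau$. Hence
\begin{equation}\label{eq:quadratic}
M_{\tau/3}M_{2\tau/3}\le m_\tau^{1/4}M_\tau .
\end{equation}

Take $\bar x=x_\tau$, and concentric balls $B_1\Subset B_2\Subset B_3\Subset B$. Fix cutoffs $\chi_1\in C_c^\infty(B_1)$, $\chi_2\in C_c^\infty(B_2)$ and $\chi_3\in C_c^\infty(B)$, equal to $1$ near $0$, on $B_1$ and on $B_3$, respectively. Write
$$
\mathcal Q(u,v)=\int(\tilde c-c)(\nabla u,\nabla v)-z(\tilde\rho-\rho)\,u\cdot v\,dx .
$$

\begin{lemma}\label{lemma:Q}
$|\mathcal Q(u^0,\chi_1v^0)|\le C\gamma^n\big(\gamma^{-N}+m_\tau^{1/4}\big)m_\tau$.
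\end{lemma}

\begin{proof}
With $u$ as in \eqref{eq:exact}, put
$$
\tilde u=U(\chi_3u),\qquad g=(\tilde A-z)\tilde u=U[A,\chi_3]u,\qquad w=\tilde u-u .
$$
By Lemma~\ref{lemma:U}, $w$ and $g$ vanish in $B_3\setminus F$. By Lemma~\ref{lemma:weighted},
$$
\|e^{-\tau(\Psi+br)}\tilde u\|_{H^1(B)}\le C\gamma^n,\qquad
\|e^{-\tau(\Psi+br)}g\|_{L^2(B_2)}\le C\gamma^ne^{-\delta\tau}.
$$
In $B$ we have
\begin{equation}\label{eq:w}
(L-z\rho)w=\tilde\rho g+\dv\big((\tilde c-c)\nabla\tilde u\big)+z(\tilde\rho-\rho)\tilde u .
\end{equation}

Apply \eqref{eq:carleman} to $\chi_2w$ with $\Theta=-\Psi-\vartheta\varphi$, noting that $br-\vartheta\varphi\le-\vartheta\varphi_1$. The last two terms of \eqref{eq:w} contribute at most $C\gamma^nM_{\vartheta\tau}$. No derivative of $f$ is needed here, because of the $H^{-1}$ norm. The term with $g$ contributes $O(\gamma^ne^{-\delta\tau})$, as $\varphi_1\ge0$ on $F\cap B$. So does the commutator with $\chi_2$, after decreasing $\delta$, as $\varphi_1$ has a positive lower bound on $F\cap(B\setminus B_1)$. Since $M_\tau\ge e^{-o(\tau)}$, we obtain
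\begin{equation}\label{eq:wbound}
\|e^{-\tau(\Psi+\vartheta\varphi)}w\|_{H^1(B_1)}\le C\gamma^nM_{\vartheta\tau},\qquad\vartheta=\tfrac23,\ 1 .
\end{equation}

Pairing \eqref{eq:w} with $v=\chi_1v^0$ gives
$$
\mathcal Q(u^0,v)=\int\tilde\rho\,g\cdot v-\int w\cdot(L-z\rho)v-\mathcal Q(u-u^0,v)-\mathcal Q(w,v).
$$
We estimate the four terms using \eqref{eq:phases}, omitting a common factor $C\gamma^ne^{\tau\varphi(x_\tau)}$. The first is bounded by $e^{-\delta\tau}$. The second is bounded by $(\gamma^{-N}+e^{-\delta\tau})M_\tau$, by \eqref{eq:residual} and \eqref{eq:wbound} with $\vartheta=1$. The third is bounded by $\gamma^{-N}M_\tau$, by \eqref{eq:exact}. The fourth is bounded by $M_{\tau/3}M_{2\tau/3}$, by \eqref{eq:wbound} with $\vartheta=2/3$. The lemma follows from \eqref{eq:Mm} and \eqref{eq:quadratic}.
\end{proof}

It remains to recover $f(x_\tau)$ from these quantities. Let $\ell$ be a coordinate functional on $\Cx^{22}$, and index the families by $\iota$. By Lemma~\ref{lemma:families} there are smooth functions $\psi_\iota$, homogeneous of degree $0$ in $(k,\tau)$ and supported in the corresponding cones, such that
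$$
\sum_\iota\psi_\iota\gamma^{-2}\beta_\iota=\ell .
$$
Fix $N=n+2$, with $n\ge0$ as in Lemma~\ref{lemma:Q}, and put $R=m_\tau^{-1/(8n+8)}$. Then $R\ge\tau^2$ for large $\tau$. Take $\psi\in C_c^\infty(\RR^3)$ equal to $1$ near $0$, and set
$$
I=(2\pi)^{-3}\sum_\iota\int\psi(k/R)\,\psi_\iota\,\gamma^{-2}\mathcal Q(u_\iota^0,\chi_1v_\iota^0)\,dk .
$$
Lemma~\ref{lemma:Q} gives
\begin{equation}\label{eq:I}
|I|\le C\big(\tau^{-1}+R^{n+1}m_\tau^{1/4}\big)m_\tau=o(m_\tau).
\end{equation}

On the other hand, let $f_\tau=fe^{-\tau(\varphi-\varphi(x_\tau))}$, so that $|f_\tau|\le2m_\tau$ on $B$. We can write
$$
\gamma^{-2}\mathcal Q(u_\iota^0,\chi_1v_\iota^0)
=\int e^{ik\cdot X+\Xi_\iota}\big(\chi_1\gamma^{-2}\beta_\iota+e_\iota\big)(f_\tau)\,dx .
$$
Here $\Xi_\iota$ is homogeneous of degree $1$ in $(k,\tau)$ and vanishes to second order at $X=0$. By \eqref{eq:phases}, $\re\Xi_\iota\le0$. The functional $e_\iota$ is $O(|X|+\gamma^{-1})$, and each $k$-derivative gains a factor $\gamma^{-1}$.

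Consider the error made by dropping $\Xi_\iota$ and $e_\iota$. Writing $e^{\Xi_\iota}-1=\Xi_\iota\int_0^1e^{s\Xi_\iota}ds$, we see that its kernel consists of integrals in $k$ with phases $ik\cdot X+s\Xi_\iota$ and symbols of size $\gamma^{-1}\langle\gamma X\rangle^2$. The $k$-gradient of each phase has length at least $|X|/2$ if $B$ is small. On a dyadic shell $\gamma\sim2^j$, integration by parts therefore bounds the kernel by $C2^{2j}\langle2^jX\rangle^{-4}$, which has $L^1$ norm $O(2^{-j})$. Summing over the shells, on which $\gamma\ge\tau$, we get
$$
I=(2\pi)^{-3}\iint\psi(k/R)e^{ik\cdot X}\chi_1\ell(f_\tau)\,dx\,dk+O(m_\tau/\tau).
$$

For every $J$, the function $\chi_1f_\tau$ differs from its Taylor polynomial of degree $J-1$ at $x_\tau$ by $O((\tau|X|)^J)$. This follows from Taylor's formula when $\tau|X|\le1$, and from the boundedness of $f_\tau$ otherwise. All moments of positive order of the Fourier transform of $\psi$ vanish. So the main term equals $\ell(f(x_\tau))+O((\tau/R)^J)$, and the error is $o(m_\tau)$ for large $J$.

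With \eqref{eq:I}, this gives $\ell(f(x_\tau))=o(m_\tau)$ for every $\ell$, which contradicts $|f(x_\tau)|=m_\tau>0$. Thus $F$ is empty, and Theorem~\ref{thm:int} is proved.

\section{Proof of Theorem~\ref{thm:bdy}}

We first determine the Taylor series at the boundary. The use of oscillating boundary data and of the Laplace transform is standard, cf.\ \cite{SU,dHNZ,ISSW}. The point here is that the second tensor is arbitrary.

\begin{lemma}\label{lemma:jet}
Under the hypotheses of Theorem~\ref{thm:bdy}, $f=(\tilde\rho-\rho,\tilde c-c)$ vanishes to infinite order on $\Gamma$.
\end{lemma}

\begin{proof}
Use boundary data $\chi(t)g(x)$, where $\chi\ge0$ is non-zero and supported in $(0,T/2)$, and take Laplace transforms. This shows that the local Dirichlet-to-Neumann maps of $L+\tau^2\rho$ and $\tilde L+\tau^2\tilde\rho$ differ by $O(e^{-\tau T/4})$ as $\tau\to+\infty$, as operators between suitable fixed Sobolev spaces.

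Let $(x',x_3)$ be boundary normal coordinates on a part of $\Gamma$. Let $u$ and $\tilde u$ solve these two elliptic equations, with boundary values $e^{i\tau\xi'\cdot x'}g(x')$ and $e^{-i\tau\xi'\cdot x'}\tilde g(x')$. Here $g,\tilde g$ are smooth and supported in a compact set $K\subset\Gamma$. By Green's formula,
\begin{equation}\label{eq:green}
\int_\Omega\tau^{-2}(\tilde c-c)(\nabla u,\nabla\tilde u)+(\tilde\rho-\rho)\,u\cdot\tilde u\,dx=O(\tau^{-\infty}).
\end{equation}

We have $u=e^{i\tau\xi'\cdot x'}V(x',\tau x_3)+u_1$, with the first term cut off away from the boundary. The profile $V(x',\cdot)$ is the decaying solution, with initial value $g(x')$, of the half-space problem with coefficients frozen at $x'$. By Korn's inequality the Dirichlet problem stays coercive after conjugation by $e^{\delta\tau\operatorname{dist}(x,K)}$, for small $\delta>0$. In the semiclassical $H^1$ norm with this weight, the first term is $O(\tau^{-1/2})$ and $u_1$ is therefore $O(\tau^{-3/2})$. The same applies to $\tilde u$.

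Suppose that $f=x_3^mf_m(x')+O(x_3^{m+1})$, with $m\ge0$. Multiply \eqref{eq:green} by $\tau^{m+1}$, let $\tau\to\infty$, and vary $g,\tilde g$. Fix a boundary point, use orthonormal coordinates there, and write $f_m=(\varrho,C)$. We obtain
\begin{equation}\label{eq:half}
\int_0^\infty x_3^m\big(C(\nabla v,\nabla\tilde v)+\varrho\,v\cdot\tilde v\big)\,dx_3=0
\end{equation}
for all decaying solutions of the frozen equations $(L+\rho)v=0$ and $(\tilde L+\tilde\rho)\tilde v=0$ with tangential frequencies $\xi'$ and $-\xi'$.

We claim that the two frozen equations have the same solutions at each tangential frequency. This is clear if $m\ge1$, so let $m=0$. Write the equations as first order systems $\pa_3Y=\mathcal NY$ and $\pa_3Y=\tilde{\mathcal N}Y$ for the pair $Y$ of displacement and traction. Both matrices are polynomial in $\xi'$. By \eqref{eq:half} and Green's formula, they have the same decaying subspace for real $\xi'$.

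The eigenvalues of $\mathcal N$ are $\pm\lambda_P$ and $\pm\lambda_S$, where $\lambda_j^2=\xi'^2+c_j^{-2}$. Analytic continuation in $\xi'$ changes the sign of either square root without changing the other. So $\tilde{\mathcal N}$ preserves the sum of either P eigenspace with either S eigenspace. Taking intersections, it preserves each of the four eigenspaces.

Let $Y$ be the Cauchy data of a plane wave $ae^{p\cdot x}$ with $a\in V_j(p)$. The displacement component of $(\tilde{\mathcal N}-\mathcal N)Y$ is $\mathcal B(ap)$, where
$$
\mathcal B(\varepsilon)=-\tilde T^{-1}(C\varepsilon)\nu,\qquad\tilde T_{ik}=\tilde c_{i3k3},\qquad\nu=(0,0,1).
$$
Thus $\mathcal B(ap)\in V_j(p)$, and by homogeneity this holds for generic $p\in\Cx^3$. For P waves it says that $\mathcal B(pp)$ is parallel to $p$. Hence $\mathcal B(\varepsilon)=\varepsilon e$ for a fixed vector $e$. For S waves it then says that $p^2\,a\cdot e=0$ whenever $a\perp p$, so $e=0$. An element of an eigenspace is determined by its displacement. It follows that $\tilde{\mathcal N}=\mathcal N$, proving the claim.

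For any $m$ we may now insert in \eqref{eq:half} the isotropic plane waves with $p=(i\xi',-\lambda_j)$ and $p'=(-i\xi',-\lambda_l)$. This gives $\beta(f_m)=0$, with $\beta$ as in \eqref{eq:beta}. After division by $\lambda_j+\lambda_l$, these $p$ fill an open piece of a totally real surface in $W_{jl}(-\nu)$. By Lemma~\ref{lemma:span}, $f_m=0$. The lemma follows by induction on $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bdy}]
Choose an open set $\Gamma'\Subset\Gamma$ with $2\sup d_S(\cdot,\Gamma')<T$. Enlarge $\Omega$ to a smooth domain $\Omega'$ by a small outward deformation of the boundary, compactly supported in $\Gamma$ and non-zero on $\Gamma'$. Put $O=\Omega'\setminus\overline\Omega$. Extend $(\rho,c)$ as a smooth isotropic medium, and extend $f$ by zero. By Lemma~\ref{lemma:jet}, this gives two smooth media on $\Omega'$ which agree on $O$.

Let $h\in C_c^\infty((0,T)\times O)$. The trace of $u^h$ on $\pa\Omega$ is supported in a compact subset of $\Gamma$. Solve the second equation in $\Omega$ with this boundary value. By hypothesis, the solution has the same traction as $u^h$ on $(0,T)\times\Gamma$. Gluing it to $u^h|_O$ gives a solution of the second problem in $\Omega'$, which must be $\tilde u^h$. Thus $u^h=\tilde u^h$ on $(0,T)\times O$, and Theorem~\ref{thm:int} applies.
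\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} M. I. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR 297 (1987).

\bibitem{BL} M. I. Belishev and I. Lasiecka, \emph{The dynamical Lam\'e system: regularity of solutions, boundary controllability and boundary data continuation}, ESAIM Control Optim. Calc. Var. 8 (2002).

\bibitem{CNO} C. I. C\^arstea, G. Nakamura and L. Oksanen, \emph{Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{dHNZ} M. V. de Hoop, G. Nakamura and J. Zhai, \emph{Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map}, arXiv:1803.01091.

\bibitem{dHUV} M. V. de Hoop, G. Uhlmann and A. Vasy, \emph{Recovery of material parameters in transversely isotropic media}, arXiv:1902.09394.

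\bibitem{DDDZ} H. Diao, Y. Dong, U. Durdiev and W. Zhou, \emph{Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity with rough coefficients}, arXiv:2611.07642.

\bibitem{EINT} M. Eller, V. Isakov, G. Nakamura and D. Tataru, \emph{Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems}, Coll\`ege de France Seminar XIV, Stud. Math. Appl. 31, North-Holland, 2002.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators}, I and IV, Springer.

\bibitem{ISY} J. Ilmavirta, T. Saksala and L. Yan, \emph{Rigidity of homogeneous Lam\'e systems}, arXiv:2602.08860.

\bibitem{ISSW} J. Ilmavirta, M. Salo, H. Schl\"uter and D. Windisch, \emph{Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map}, arXiv:2611.04856.

\bibitem{LMOSZ} M. Lassas, S. Ma, L. Oksanen, M. Salo and J. Zhai, \emph{Determination of an anisotropic perturbation in elastic inverse scattering}, arXiv:2604.27390.

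\bibitem{MR} A. L. Mazzucato and L. V. Rachele, \emph{On uniqueness in the inverse problem for transversely isotropic elastic media with a disjoint wave mode}, Wave Motion 44 (2007).

\bibitem{OAI} OpenAI, \emph{Global uniqueness for the smooth isotropic elasticity inverse problem}, preprint, 2026, github.com/openai/math.

\bibitem{Pl} A. Pli\'s, \emph{A smooth linear elliptic differential equation without any solution in a sphere}, Comm. Pure Appl. Math. 14 (1961).

\bibitem{Ra} L. V. Rachele, \emph{An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior}, J. Differential Equations 162 (2000).

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Local recovery of the compressional and shear speeds from the hyperbolic DN map}, Inverse Problems 34 (2018).

\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{Inverse boundary value problems at the boundary---continuous dependence}, Comm. Pure Appl. Math. 41 (1988).

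\bibitem{Ta} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995).

\bibitem{Zou} Y. Zou, \emph{Partial global recovery in the elastic travel time tomography problem for transversely isotropic media}, arXiv:1910.01052.

\end{thebibliography}

\end{document}
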